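\documentclass[11pt,a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb,mathrsfs}

\theoremstyle{plain}
  \newtheorem{theo}[subsection]{Theorem}
  \newtheorem{prop}[subsection]{Proposition}
  \newtheorem{lemm}[subsection]{Lemma}
  \newtheorem{coro}[subsection]{Corollary}
\theoremstyle{remark}
  \newtheorem{defi}[subsection]{Definition}
  \numberwithin{equation}{subsection}

\def\C{\mathbf C}
\def\Q{\mathbf Q}
\def\Z{\mathbf Z}
\def\PP{\mathbf P}
\def\OO{\mathfrak O}
\def\End{\operatorname{End}}
\def\Ker{\operatorname{Ker}}
\def\Tr{\operatorname{Tr}}
\let\eps\varepsilon
\let\phi\varphi
\let\mathcal\mathscr
\def\mylab#1{{\itshape #1. ---}\ \ignorespaces}

\begin{document}

\title[Crystalline periods and the thrice-punctured line]
      {Crystalline periods and good reduction\\ over the thrice-punctured line}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Good reduction, crystalline cohomology, periods, monodromy,
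arithmetic holonomy bounds}
\subjclass{14F30, 14D05, 11G35}

\begin{abstract}
Consider a smooth projective scheme over the projective line minus
$0,1,\infty$, taken over the ring of integers of an arbitrary number field.
We prove that the cohomology of its fibres has trivial monodromy in all degrees
at most~$6$, and that in degree $i\geq7$ the local monodromy is unipotent with
Jordan blocks of size at most $i-3$. The proof applies the product formula to a
determinant of periods, whose denominators are controlled by the crystalline
Frobenius and Poincar\'e duality.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper proves a counterpart, for degenerating families, of the theorems of
Fontaine and Abrashkin on varieties with good reduction everywhere.

Throughout, $K$ is a number field embedded in $\C$, with ring of integers
$\OO_K$. We put
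$$U=\PP^1_{\OO_K}\setminus\{0,1,\infty\}$$
and we fix a smooth projective morphism $f:X\to U$. No prime is inverted, and
nothing is assumed about the way $X$ degenerates at the three punctures.

Three kinds of obstruction to the existence of such objects are known.
\begin{enumerate}
\def\theenumi{\alph{enumi}}
\item
\mylab{Torsion periods and ramification}
The points of a finite flat group scheme are tied to its differential forms and
to its Dieudonn\'e module by period pairings, due to Fontaine~\cite{F82} and to
Chambert-Loir~\cite{CL}. The main global result in this circle of ideas is that
there is no non-zero abelian scheme over $\Z$~\cite{F85}. More generally, the
generic fibre of a smooth proper $\Z$-scheme has $h^{a,b}=0$ for $a\neq b$ and
$a+b\leq3$ (Abrashkin~\cite{Ab}, Fontaine~\cite{F93}). These proofs end with a
discriminant bound, which confines them to very small number fields.
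\item
\mylab{Singular fibres}
A non-isotrivial semistable family of curves over $\PP^1_\C$ has at least four
singular fibres (Beauville~\cite{Bea}). This geometric obstruction disappears in
degree~$2$: the symmetric square of the Legendre local system has unipotent
monodromy at $0$, $1$ and $\infty$.
\item
\mylab{Power series with small denominators}
The rationality theorems of Borel, P\'olya and Dwork have grown, through the
work of Andr\'e~\cite{An} and Bost--Charles~\cite{BC}, into the arithmetic
holonomy bounds of Calegari, Dimitrov and Tang~\cite{CDT}; see also the
survey~\cite{Li}. For series that continue analytically over
$\C\setminus\{0,1\}$, these bounds apply when the denominator of the $n$-th
coefficient grows like $e^{\tau n}$ with $\tau<\log16=2.77\ldots$ The standard
estimate for periods of degree $i$ only gives $\tau\leq i$.
\end{enumerate}

The last section of~\cite{CL} calls for an extension of the crystalline theory
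of periods to degenerating situations. We take up the global question in that
setting, over the simplest hyperbolic base.

\begin{theo}\label{thA}
For $i\leq6$, the local system $R^if_*\Q$ on $U(\C)$ is constant. In particular,
if the fibres of $f$ have dimension at most $6$, the monodromy acts trivially on
all of their rational cohomology.
\end{theo}

\begin{theo}\label{thB}
Let $i\geq7$, and let $T$ be the local monodromy of $R^if_*\Q$ at $0$, $1$ or
$\infty$. Then $(T-1)^{i-3}=0$. Moreover $(T-1)^{i-5}=0$ as soon as $i$ exceeds
an absolute constant.
\end{theo}

The field $K$ is arbitrary, and so are the Betti numbers. Thus a family over
$\PP^1\setminus\{0,1,\infty\}$ with non-trivial monodromy in some degree $\leq6$
has bad reduction which no extension of the number field can remove. The same
holds in every degree $i\geq1$ for a family with a maximally unipotent
degeneration.

The proof belongs to~(c), and the crystalline theory enters through the
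Frobenius on the limit cohomology at a puncture. Let $N$ be the residue of the
Gauss--Manin connection and $N^k$ its last non-zero power. The image of $N^k$ has
weight $w=i-k$. A single period coming from this image may have denominators with
$\tau=w$. We use all of these periods at once, in one determinant. Poincar\'e
duality then replaces $w$ by the average $w/2$, whatever the slopes of Frobenius
are. This handles $k\geq3$. For $k\leq2$, a Higgs bundle argument leaves only the
symmetric square of the Legendre family, which has bad reduction at~$2$.

The archimedean estimate, and the analytic map to which we apply it, are taken
from~\cite{BC} and~\cite{CDT}. We give a proof in the vector-valued form that we
need.

\section{Crystalline theory near a puncture}\label{sec:cris}

\subsection{}\label{setup}
We may assume that $f$ has pure relative dimension $\nu$. By the hard Lefschetz
theorem we may also assume that $i\leq\nu$. Let $\mathcal H$ be Deligne's
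extension to $\PP^1_K$ of the $i$-th relative de Rham cohomology of $X_K$. It is a
vector bundle with a logarithmic connection $\nabla$, and the eigenvalues of the
residues lie in $\Q\cap[0,1[$ (\cite{D70}, \cite{Ka}). If $\eta$ is a relatively
ample class, then
$$\langle x,y\rangle=\Tr(\eta^{\nu-i}xy)$$
is a perfect horizontal pairing over $U_K$.

The monodromy is semisimple~\cite{D71}. After a finite extension of $K$, we may
therefore write $\mathcal H$ as a direct sum of connections that are absolutely
irreducible over $U_K$. We call them the \emph{summands} of $\mathcal H$.

Let $H$ be the fibre of $\mathcal H$ at $t=0$, and put $R=\dim H$. We trivialize
each summand over the affine line. This identifies the sections of $\mathcal H$
with $H[t]$, and
$$\theta:=\nabla_{t\,d/dt}=t\frac d{dt}+\Gamma(t),\qquad
\Gamma\in\End(H)[t,1/(1-t)].$$
The residue at $0$ is $N=\Gamma(0)$. The automorphisms of $U$ permute the three
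punctures, so anything proved at $0$ also holds at $1$ and at $\infty$.

We fix a basis of $H$ adapted to the summands. Norms and integrality refer to
this basis. For a place $v$ of $K$ above a prime $p$, we normalize $|p|_v=1/p$,
and $\OO_v$ is the ring of integers of $K_v$.

\subsection{}\label{facts}
Since $f$ is smooth and projective at every finite place $v$, the connection
$\mathcal H$ is the realization of an overconvergent $F$-isocrystal on the
reduction of $U$ at $v$. This is Berthelot's theorem for liftable morphisms
\cite[Th\'eor\`eme~5]{Ber}; see also \cite{Og} and the account in~\cite{La}. We use
the following two consequences.

(C) For \emph{every} finite place $v$ and every $\eps>0$, the matrix of
$\nabla_{d/dt}^n/n!$ has $v$-adic Gauss norm $O(e^{\eps n})$.

(F) For all but finitely many $v$, the field $K_v$ is absolutely unramified,
with Frobenius $\sigma$, and there is an operator $\Phi$ on $\mathcal H$ with the
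following properties. It is semilinear for $\sigma$ and $t\mapsto t^p$. Its
matrix $A(t)$ is analytic and invertible outside three discs of radius $<1$
around the punctures, and has Gauss norm $\leq1$. Finally,
$$\theta\Phi=p\,\Phi\theta,\qquad
\langle\Phi x,\Phi y\rangle=p^i\langle x,y\rangle^\sigma(t^p).$$
The bound on the Gauss norm holds because, for almost all $v$, our basis is a
basis of the relative crystalline cohomology~\cite{BO}.

The next lemma is a form of the transfer theorem of Christol and Dwork
(see~\cite{DGS}). We include a short proof.

\begin{lemm}\label{transfer}
The residue $N$ is nilpotent. There is a unique series
$Y=\sum Y_nt^n\in\End(H)[[t]]$ such that $Y_0=1$ and
$\theta(Y\gamma)=YN\gamma$ for all $\gamma\in H$. At every finite place, $Y$ and
$Y^{-1}$ converge on the open unit disc.
\end{lemm}

\begin{proof}
We have $\binom\theta n=t^n\nabla_{d/dt}^n/n!$. By (C) and the Leibniz rule, this
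operator has norm $O(e^{\eps n})$ on $H[t,1/(1-t)]$. On that module the Gauss
norm is the supremum of the norms of the Taylor coefficients at $0$. Taking
constant terms, we get $\|\binom Nn\|_v=O(e^{\eps n})$.

Suppose that an eigenvalue $\alpha$ of $N$ is not zero. Then $\alpha$ is not an
integer, so $|\alpha|_v>1$ for some $v$. This gives
$|\binom\alpha n|_v\geq|\alpha|_v^n$, a contradiction. Hence $N$ is nilpotent.
The same holds at $1$ and $\infty$. In particular the pairing extends to a
perfect pairing on $\mathcal H$, for which $N$ is skew.

Write $\Gamma=\sum\Gamma_jt^j$. The condition on $Y$ reads
\begin{equation}\label{rec}
nY_n+NY_n-Y_nN=-\sum_{j=1}^n\Gamma_jY_{n-j},
\end{equation}
and this determines the $Y_n$.

Consider the polynomial
$$\pi_n(x)=\prod_{j=1}^n\Bigl(1-\frac xj\Bigr)^R
=\Bigl(\sum_{j=0}^n(-1)^j\binom xj\Bigr)^R.$$
The second expression shows that $\pi_n(\theta)$ has norm $O(e^{\eps n})$ for
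every $\eps>0$. A constant section $\gamma\in H$ can be written as
$\sum_{j\geq0}t^jY\gamma_j$, with $\gamma_j\in H$ and $\gamma_0=\gamma$. On the
$j$-th term $\theta$ acts through $j+N$, and $\pi_n(j+N)=0$ for $1\leq j\leq n$.
Therefore
$$\pi_n(\theta)\gamma\equiv Y\pi_n(N)\gamma\pmod{t^{n+1}}.$$
The inverse of $\pi_n(N)$ is a polynomial in $N$ of degree $<R$ whose
coefficients have absolute value $\leq n^R$. It follows that
$\|Y_n\|_v=O(e^{\eps n})$ for every $\eps>0$.

Finally, $\langle Y\gamma,Y\gamma'\rangle$ has derivative zero, so it is
constant. Thus $Y^{-1}$ is obtained from the transpose of $Y$ by multiplying by
polynomial matrices, and it converges as well.
\end{proof}

\subsection{The periods of lowest weight}\label{defP}
Until the end of \S\ref{sec:det} we assume that $N\neq0$. Let $k\geq1$ be the
largest integer such that $N^k\neq0$, and put $w=i-k$.

For a summand $\mathcal V$, let $r(\mathcal V)$ be its rank and $d(\mathcal V)$
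the rank of $N^k$ on its fibre at $0$. Choose a summand with $d(\mathcal V)>0$ and
put $m=r(\mathcal V)/d(\mathcal V)$. Since $d(\mathcal V)$ counts the Jordan
blocks of size $k+1$, we have
\begin{equation}\label{mk}
m\geq k+1.
\end{equation}
Let $\mathcal W$ be the sum of all the summands $\mathcal V'$ with
$r(\mathcal V')=m\,d(\mathcal V')$, and let $W\subset H$ be its fibre at $0$. We
put
$$P=N^kW,\qquad d=\dim P.$$
Then $\mathcal W$ has rank $md$. For $\gamma\in P$ we have $N\gamma=0$, so
$Y\gamma$ is a horizontal section of $\mathcal W$. We fix a basis of $P$ and
write $P_v$ for the $\OO_v$-lattice that it spans.

\begin{prop}\label{denom}
For all but finitely many places $v$, of residue characteristic $p$, the
following hold.
\begin{enumerate}
\item $Y_n$ is integral for $n<p$, and $\|Y_n\|_v\leq n^i$ for all $n\geq1$.
\item There are a basis $\gamma_1,\dots,\gamma_d$ of $P_v$ and integers
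$s_1,\dots,s_d\geq0$ such that $p^{s_a}Y_n\gamma_a$ is integral for all $n<p^2$.
They can be chosen so that $s_a+s_{d+1-a}=w$ for all $a$.
\end{enumerate}
\end{prop}

\begin{proof}
We discard the finitely many places where (F) fails, or where one of the
finitely many fixed bases and pairings below is not well behaved integrally.
For $n<p$, the operator on the left of~\eqref{rec} is invertible over $\OO_v$.
Hence $Y_n$ is integral for $n<p$.

\emph{The limit Frobenius.} By Lemma~\ref{transfer}, the columns of $Y$ form a
basis of $\mathcal H$ on the open unit disc, in which $\theta=t\,d/dt+N$. On an
annulus $\alpha<|t|<1$, let $\sum_{j\in\Z}B_jt^j$ be the matrix of $\Phi$ in this
basis. The relation $\theta\Phi=p\Phi\theta$ gives $(j+N)B_j=pB_jN^\sigma$. As
$N$ is nilpotent, $B_j=0$ for $j\neq0$. Thus
\begin{equation}\label{frob}
A(t)\,Y^\sigma(t^p)=Y(t)\,B_0 .
\end{equation}
So $A$ is analytic on the whole open disc, and $A(0)=B_0$. Its Gauss norm is at
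most $1$, so its Taylor coefficients are integral.

Let $\phi$ be the $\sigma$-linear automorphism of $H\otimes K_v$ with matrix
$B_0$. It is integral, and
$$N\phi=p\,\phi N,\qquad\langle\phi x,\phi y\rangle=p^i\langle x,y\rangle^\sigma.$$
In particular $p^iB_0^{-1}$ is integral. By~\eqref{frob} and induction on $e$,
the matrix $p^{ie}Y_n$ is integral for $n<p^{e+1}$. This proves~(1). Since
$Y^\sigma(t^p)$ is integral modulo $t^{p^2}$, we also obtain from~\eqref{frob}:
\begin{equation}\label{key}
\text{$Y_n\phi(\gamma)$ is integral if $\gamma$ is integral and $n<p^2$.}
\end{equation}

\emph{Stability of $P$.} Let $\mathcal A$ be the algebra of horizontal
endomorphisms of $\mathcal H\otimes K_v$, and let $e\in\mathcal A$. The relation
$e'\Phi=\Phi e$ defines a horizontal endomorphism $e'$, analytic outside three
discs of radius $<1$. By the Laurent series argument just used, its matrix in
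the basis $Y$ is constant. Hence $e'$ extends over the disc at $0$, and likewise
over the other two. By rigid GAGA, $e'\in\mathcal A$.

The map $e\mapsto e'$ is a $\sigma$-linear automorphism of the algebra
$\mathcal A$. It therefore permutes the primitive central idempotents, which are
the projectors onto the isotypic components. Since $e'(0)=\phi\,e(0)\phi^{-1}$, it
preserves the ranks of $e(0)$ and of $N^ke(0)$. So it fixes the projector onto
$\mathcal W$. Consequently $\phi$ preserves $W\otimes K_v$ and $P\otimes K_v$.

\emph{Duality.} A summand and its dual have the same invariants $r$ and $d$.
Hence $\mathcal W$ is orthogonal to the remaining summands, and the pairing is
perfect on $W$. As $N$ is skew, the formula
$$(N^kx,N^ky)=\langle x,N^ky\rangle\qquad(x,y\in W)$$
defines a perfect pairing on $P$. From $N^k\phi=p^k\phi N^k$ we get
$$(\phi\gamma,\phi\gamma')=p^{w}(\gamma,\gamma')^\sigma .$$
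For almost all $v$, the lattice $P_v$ is self-dual for this pairing and consists
of all the integral vectors of $P\otimes K_v$. Then the matrix $B$ of $\phi$ on
$P_v$ is integral, and it has the same elementary divisors as $p^wB^{-1}$.

Write these elementary divisors as $p^{s_a}$ with $s_1\leq\dots\leq s_d$. Then
$s_a+s_{d+1-a}=w$. Choose a basis $(\gamma_a)$ of $P_v$ such that
$(p^{s_a}\gamma_a)$ is a basis of $\phi(P_v)$. Assertion (2) now follows
from~\eqref{key}.
\end{proof}

The basis $(\gamma_a)$ depends on $v$, so the small values of $s_a$ need not
benefit any one $K$-rational period. A determinant does not see the choice of
basis.

\section{Construction of a determinant of periods}\label{sec:det}

\subsection{}
Let $\epsilon_1,\dots,\epsilon_d$ be the basis of $P^\vee$ dual to the fixed
basis of $P$. We consider $M=(m+2)d$ elements $g_1,\dots,g_M$ of $P^\vee[[t]]$, of
three kinds:
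\begin{itemize}
\item the $d$ \emph{constants} $\epsilon_a$;
\item the $d$ \emph{logarithms} $\log(1-t)\,\epsilon_a$;
\item the $md$ \emph{periods} $\gamma\mapsto\omega(Y\gamma)$, where $\omega$ runs
through the coordinate forms of $W$.
\end{itemize}
Let $D$ be a large integer. Implied constants will not depend on $D$.

We begin with a zero estimate, proved by Shidlovsky's Wronskian method
(compare~\cite{BB}).

\begin{lemm}\label{zero}
There is a constant $c$ with the following property. If
$Q_1,\dots,Q_M\in K[t]$ have degree $<D$ and are not all zero, then
$\sum Q_lg_l$ vanishes at $t=0$ to order $<(m+2)D+c$.
\end{lemm}

\begin{proof}
The space $P$ and the span of the $g_l$ both decompose according to the summands
of $\mathcal W$, and all these summands have the same ratio $m$. So we may assume
that $\mathcal W$ is irreducible. It is non-trivial, because its residue is not
zero.

Let $\mathcal L=\mathcal Oe_0\oplus\mathcal Oe_1$, with $\nabla e_0=0$ and
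$\nabla e_1=e_0\,dt/(t-1)$. The formal linear form $\ell$ given by $\ell(e_0)=1$
and $\ell(e_1)=\log(1-t)$ is horizontal. Put
$$\mathcal M=\mathcal W^\vee\oplus(\mathcal L\otimes P^\vee).$$
This is a logarithmic connection on $\PP^1$ with nilpotent residues. Each
$\gamma\in P$ defines a horizontal linear form $S_\gamma$ on its completion at
$0$, namely
$$S_\gamma(\omega,\,e\otimes\epsilon)=\omega(Y\gamma)+\ell(e)\epsilon(\gamma).$$
The $Q_l$ define a non-zero section $x$ of $\mathcal M$, regular except for a
pole of order $\leq D+O(1)$ at $\infty$. The series $\sum Q_lg_l$ is
$\gamma\mapsto S_\gamma(x)$.

Let $\mathcal M'$ be the smallest $\nabla$-stable subbundle containing $x$, and
let $r'\geq1$ be its rank. Its residues are nilpotent, so it has degree $0$. Let
$P_0$ be the space of those $\gamma$ for which $S_\gamma$ vanishes on
$\mathcal M'$, and put $d'=d-\dim P_0$. We claim that
\begin{equation}\label{ss}
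r'\leq(m+2)d'.
\end{equation}
Suppose first that $\mathcal M'$ projects non-trivially to $\mathcal W^\vee$. The
two terms of $\mathcal M$ have no common composition factor, so $\mathcal M'$
contains $\mathcal W^\vee$. Then $d'=d$, and \eqref{ss} is clear. Otherwise
$\mathcal M'\subset\mathcal L\otimes P^\vee$. Since $1$ and $\log(1-t)$ are
linearly independent over $K(t)$, we then have
$\mathcal M'\subset\mathcal L\otimes P_0^\perp$, and $r'\leq2d'$.

Put $\delta=(1-t)\theta$. The Wronskian
$x\wedge\delta x\wedge\dots\wedge\delta^{r'-1}x$ is a non-zero section of
$\det\mathcal M'$. Its only pole is at $\infty$, and has order $\leq r'D+O(1)$.

Assume that every $S_\gamma(x)$ is divisible by $t^n$. Then so is every
$S_\gamma(\delta^jx)$. As the residue is nilpotent, a horizontal linear form that
vanishes on the fibre at $0$ is zero. Hence $d'$ of the forms $S_\gamma$ belong
to a basis of the dual of $\mathcal M'$ over $K[[t]]$. It follows that the
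Wronskian vanishes to order $\geq d'n$ at $0$. Thus $d'n\leq r'D+O(1)$, and we
conclude by~\eqref{ss}.
\end{proof}

Put $L=\lceil(m+2)D+c\rceil$. Consider the matrix whose $MD$ columns are the
series $t^jg_l$ with $0\leq j<D$. Its rows are indexed by the pairs $(n,a)$ with
$0\leq n<L$ and $1\leq a\leq d$, and row $(n,a)$ holds the coefficient of
$t^n\epsilon_a$. By Lemma~\ref{zero} the columns are independent.

Order the rows lexicographically. The \emph{leading position} of a non-zero
series is the first row where it has a non-zero coefficient. The non-zero
elements of the span of the columns have exactly $MD$ leading positions.

\begin{defi}
We let $\Delta\in K^*$ be the minor formed by these $MD$ rows.
\end{defi}

At most $d$ of these rows share a given value of $n$. Hence the sum $\Sigma$ of
their indices $n$ satisfies
\begin{equation}\label{sigma}
\Sigma\geq\tfrac12\,d(m+2)^2D^2-O(D).
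\end{equation}
For a place $v$ above $p$, put $c_v=[K_v:\Q_p]/[K:\Q]$.

\begin{prop}\label{finite}
If $w_0\geq\max(w,1)$, then
$$\sum_{v\nmid\infty}c_v\log|\Delta|_v\leq
\Bigl(w_0\,\frac{m^2+4m}4+\frac{m+3}2\Bigr)dD^2+o(D^2).$$
\end{prop}

\begin{proof}
At any fixed place, Lemma~\ref{transfer} shows that the entries of the matrix
are $O(e^{\eps D})$ for every $\eps>0$. So the places excluded in
Proposition~\ref{denom} contribute at most $o(D^2)$.

We turn to the other places. If $p\geq L$, the matrix is integral. If
$p\leq\sqrt L$, its entries have absolute value at most $L^{i+1}$, and all these
places together contribute $O(D^{3/2}\log D)$.

There remains the range $\sqrt L<p<L$. Replace the basis of $P$ by the basis
$(\gamma_a)$ of Proposition~\ref{denom}, and $(\epsilon_a)$ by the dual basis.
This amounts to row and column operations that are invertible over $\OO_v$. By
the Cauchy--Binet formula, it suffices to bound a non-zero term in the expansion
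of a maximal minor of the new matrix. Such a term matches each column with a
different row.

Fix $a$. All entries of the row $(n,a)$ are integral if $n<p$. If $n\geq p$, they
have valuation $\geq0$ in the constant columns, $\geq-1$ in the logarithmic
columns, and $\geq-s_a$ in the period columns. Among the rows $(n,a)$ with
$n\geq p$, let $x_a$ be the number matched with period columns and $y_a$ the
number matched with logarithmic columns. The term then has valuation at least
$$-\sum_a(s_ax_a+y_a).$$

The columns $t^j\epsilon_a$ and $t^j\log(1-t)\epsilon_a$ vanish outside the rows
$(n,a)$. So exactly $D$ of these $L$ rows are matched with constant columns, and
exactly $D$ with logarithmic columns. For $b>0$ define
$$h_b(\xi)=\min\bigl(b,\ \max(0,m+2-\xi)\bigr),$$
and abbreviate $h_b(p/D)$ to $h_b$. Up to errors $O(1)$, which we omit, we have
$$x_a\leq Dh_m,\qquad y_a\leq Dh_1,\qquad x_a+y_a\leq Dh_{m+1}.$$
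Therefore
$$s_ax_a+y_a\leq
\begin{cases}
Dh_1&\text{if }s_a=0,\\
D\bigl((s_a-1)h_m+h_{m+1}\bigr)&\text{if }s_a\geq1.
\end{cases}$$
Add these bounds for $a$ and for $d+1-a$. We have $s_a+s_{d+1-a}=w\leq w_0$ and
$h_1\leq h_{m+1}\leq h_m+h_1$. In every case the sum is thus at most
$D((w_0-1)h_m+h_{m+1}+h_1)$. Hence
$$\log|\Delta|_v\leq
\Bigl(\frac{dD}2\bigl((w_0-1)h_m+h_{m+1}+h_1\bigr)+O(1)\Bigr)\log p,$$
uniformly in $v$.

For each $p$, the weights $c_v$ add up to $1$. For $b\leq m+2$, the prime number
theorem gives
$$\sum_ph_b(p/D)\log p\sim D\int_0^{m+2}h_b(\xi)\,d\xi
=D\Bigl(b(m+2)-\frac{b^2}2\Bigr).$$
For $b=m$, $m+1$ and $1$, the integral equals $\frac{m^2}2+2m$,
$\frac{m^2}2+2m+\frac32$ and $m+\frac32$ respectively. The proposition follows.
\end{proof}

\subsection{The infinite places}
Call a function $\psi$ \emph{admissible} if it is holomorphic on a disc of
radius $>1$ centred at $0$, vanishes there only at $0$, omits the value $1$, and
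satisfies $|\psi'(0)|>1$. Let $\mu$ be the image under $\psi$ of the Haar
probability measure of the unit circle. The Bost--Charles integral of $\psi$ is
$$I(\psi)=\iint\log|t-t'|\,d\mu(t)\,d\mu(t').$$
It converges absolutely.

\begin{prop}\label{infinite}
For every admissible $\psi$ and every embedding of $K$ in $\C$,
$$\log|\Delta|\leq
\Bigl(-\frac{(m+2)^2}2\log|\psi'(0)|+\frac{m+2}2\,I(\psi)\Bigr)dD^2+o(D^2).$$
\end{prop}

\begin{proof}
The connection $\psi^*\mathcal H$ has a single singularity, at $0$, and it is
regular. Its formal horizontal sections therefore converge and extend to the
whole disc. The function $\log(1-\psi)$ is holomorphic there too. So all the
$g_l\circ\psi$ are holomorphic near the closed unit disc.

Let $t_1,\dots,t_D$ be distinct complex numbers, and put
$Q_j=\prod_{j'\neq j}(t-t_{j'})$. These polynomials form a basis of the
polynomials of degree $<D$. Their determinant with respect to the monomials has
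absolute value $\prod_{j<j'}|t_j-t_{j'}|$.

Give the complex span of the columns the hermitian structure for which the
$Q_jg_l$ are orthonormal. By the Gram--Schmidt process, it has an orthonormal
basis whose elements have distinct leading positions. The product of their
leading coefficients has absolute value
$$|\Delta|\prod_{j<j'}|t_j-t_{j'}|^M .$$

Let $g$ be an element of this basis, with leading position $(n,a)$ and leading
coefficient $\kappa$. The $a$-th coordinate of $g\circ\psi$ begins with
$\kappa\,\psi'(0)^nz^n$. On the unit circle it is bounded by
$C\sqrt D\max_j|Q_j\circ\psi|$, where $C$ depends only on $\psi$ and the $g_l$.
Jensen's inequality gives
$$\log|\kappa|+n\log|\psi'(0)|\leq\int\max_j\log|Q_j|\,d\mu+\log(C\sqrt D).$$
Summing over the basis, we obtain
\begin{multline}\label{jensen}
\log|\Delta|+M\sum_{j<j'}\log|t_j-t_{j'}|+\Sigma\log|\psi'(0)|\\
\leq MD\Bigl(\int\max_j\log|Q_j|\,d\mu+\log(C\sqrt D)\Bigr).
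\end{multline}

We now integrate \eqref{jensen} over $(t_1,\dots,t_D)$ with respect to
$\mu^{\otimes D}$. The second term on the left becomes $M\binom D2I(\psi)$. For
the right-hand side, note that for every $\beta>0$
$$\max_j\log|Q_j(t)|\leq\sum_j\log|t-t_j|+\beta
+\sum_j\max\bigl(0,\,-\log|t-t_j|-\beta\bigr).$$
The mean of each term of the last sum tends to $0$ as $\beta\to\infty$. Taking
$\beta=\sqrt D$, we see that the mean of the integral in~\eqref{jensen} is at most
$D\,I(\psi)+o(D)$. Hence
$$\log|\Delta|\leq-\Sigma\log|\psi'(0)|+\tfrac12MD^2I(\psi)+o(D^2).$$
It remains to use~\eqref{sigma} and $M=(m+2)d$.
\end{proof}

\subsection{Choice of the map}\label{map}
Following~\cite{CDT}, we take
$$\psi_1(z)=1-\Bigl(\frac{1-z}{1+z}\Bigr)^4=\frac{8(z+z^3)}{(1+z)^4},
\qquad\psi_\rho(z)=\psi_1(\rho z).$$
For $|z|<1$ the quotient $(1-z)/(1+z)$ lies in the right half-plane. So
$\psi_\rho$ is admissible for $1/8<\rho<1$, and $\psi_\rho'(0)=8\rho$. The Mahler
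measure is continuous on polynomials of bounded degree~\cite{Bo}, whence
$I(\psi_\rho)\to I(\psi_1)$ as $\rho\to1$.

Let us recall the value of this limit. On the unit circle, $\psi_1=1-y^4$ with $y$
real and distributed according to $dy/\pi(1+y^2)$. For this law, the mean of
$\log|y-a|$ is $\log|\sqrt{-1}-a|$ whenever $\operatorname{Im}a\leq0$. Let $y'$ be
an independent copy of $y$. Then $\log|y-y'|$ and $\log|y+y'|$ both have mean
$\log2$. The mean of $\log(y^2+y'^2)$ is
$$\frac4\pi\int_0^\infty\frac{\log(1+y')}{1+y'^2}\,dy'=\log2+\frac{4G}\pi,$$
where $G=0.91596\ldots$ is Catalan's constant. Thus
$$I(\psi_1)=\log8+\frac{4G}\pi .$$

\begin{theo}\label{main}
If $k\geq3$, then $i\geq k+4$. If $k$ exceeds an absolute constant, then
$i\geq k+6$.
\end{theo}

\begin{proof}
Apply the product formula to $\Delta$ and let $D$ tend to infinity.
Propositions~\ref{finite} and~\ref{infinite} give
\begin{equation}\label{ineq}
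\frac{(m+2)^2}2\log|\psi'(0)|-\frac{m+2}2\,I(\psi)
\leq w_0\,\frac{m^2+4m}4+\frac{m+3}2
\end{equation}
for every admissible $\psi$ and every $w_0\geq\max(w,1)$.

Suppose that $k\geq3$ and $w\leq3$. Take $w_0=3$ and $\psi=\psi_\rho$, and let
$\rho$ tend to $1$. By~\S\ref{map},
$$\frac{(m+1)(m+2)}2\log8-\frac{2G}\pi(m+2)
\leq\frac34m^2+\frac72m+\frac32 .$$
Since $\log8>2.079$ and $2G/\pi<0.584$, this implies
$$0.2895\,m^2-0.9655\,m-0.589<0.$$
The left-hand side equals $0.181$ at $m=4$ and increases from there on. But
$m\geq4$ by~\eqref{mk}. This contradiction shows that $w\geq4$.

Suppose next that $w\leq5$. The modular function $\lambda(q)=16q-128q^2+\cdots$ is
holomorphic for $|q|<1$, vanishes only at $0$, and omits $1$. So
$\psi(z)=\lambda(9z/10)$ is admissible. Take $w_0=5$ in~\eqref{ineq}. The
coefficient of $m^2$ is $\frac12\log14.4>1.33$ on the left and $1.25$ on the
right. Hence $m$ is bounded by an absolute constant, and so is $k$.
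\end{proof}

\section{Comparisons}

Theorem~\ref{main} says nothing when all the Jordan blocks have size at most~$3$.
We first settle this case by comparison with the Legendre family. We then relate
the results to the theories recalled in the introduction.

\subsection{The Legendre family}
Let $\mathbb S$ be the symmetric square of the first complex cohomology of the
curves $y^2=x(x-1)(x-t)$. It is an irreducible local system of rank $3$ on
$U(\C)$, and its three local monodromies are unipotent. The following lemma is a
Hodge-theoretic version of one of the special cases in Kostov's work on the
unipotent Deligne--Simpson problem~\cite{Ko}.

\begin{lemm}\label{higgs}
Let $\mathbb V$ be a non-trivial irreducible local system on $U(\C)$ that
underlies a polarizable complex variation of Hodge structure. If its three local
monodromies satisfy $(T-1)^3=0$, then $\mathbb V\simeq\mathbb S$.
\end{lemm}

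\begin{proof}
Let $E$ be the graded bundle of the Hodge filtration on Deligne's extension of
$\mathbb V$. The sheaf of logarithmic differentials is $\mathcal O(1)$, so the
Higgs field is a map $\vartheta:E\to E(1)$. It lowers the grading by one. Since
the local monodromies are unipotent, the Higgs bundle $(E,\vartheta)$ is stable of
degree $0$ and determines $\mathbb V$ (Simpson~\cite{Si}). The local system
$\mathbb S$ satisfies the hypotheses of the lemma. It is therefore enough to show
that there is only one possibility for $(E,\vartheta)$.

The residues of $\vartheta$ are the graded parts of those of the connection, so
their cubes vanish. Hence $\vartheta^3:E\to E(3)$ vanishes at the three punctures,
and defines an endomorphism of $(E,\vartheta)$. This endomorphism is nilpotent, so
it is zero by stability. Thus $\vartheta^3=0$.

For $j=0,1,2$, put $E_j=\Ker\vartheta^{j+1}/\Ker\vartheta^j$. These are graded
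vector bundles, and $\vartheta$ induces injections $E_2\to E_1(1)\to E_0(2)$. In
particular their ranks satisfy $a_2\leq a_1\leq a_0$.

The rank of $E$ exceeds $1$, because a local system of rank one with unipotent
local monodromies is trivial. By stability, every line subbundle of $E_0$ then
has negative degree. So $E_j$ is a sum of line bundles of degree $\leq j-1$, and
$$0=\deg E\leq a_2-a_0\leq0.$$
It follows that $a_0=a_1=a_2$ and that $E_2\simeq\mathcal O(1)^{a_2}$.

At the generic point, all the Jordan blocks of $\vartheta$ now have size $3$.
There $\Ker\vartheta^2$ is the image of $\vartheta$, so it has no component in the
top degree of the grading. The top graded piece of $E$ is therefore a direct
summand of $E_2$, and it contains a line bundle $\Lambda\simeq\mathcal O(1)$. The
Higgs subsheaf generated by $\Lambda$ is
$\mathcal O(1)\oplus\mathcal O\oplus\mathcal O(-1)$, and both of its Higgs maps are
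isomorphisms. It has degree $0$, so it is equal to $E$.
\end{proof}

\begin{lemm}\label{two}
No summand of $\mathcal H$ has monodromy $\mathbb S$.
\end{lemm}

\begin{proof}
By the Riemann--Hilbert correspondence, such a summand would be isomorphic over
$\C$, hence over $K$, to the symmetric square of the Legendre connection. The
series
$$F(t)=\sum_{n\geq0}b_n\,(t/16)^n,\qquad b_n=\binom{2n}n^2,$$
is a period of the Legendre family. So $F^2$ would be the value of a linear form
on $\mathcal H$, regular over $U_K$, on a horizontal section $Y\gamma$. By
Lemma~\ref{transfer}, $F^2$ would converge on the $2$-adic open unit disc.

Now $b_j$ is divisible by $4$ for $j>0$, and $b_n\equiv4\pmod8$ when $n$ is a
power of $2$. For such $n$ we get
$$\sum_{j=0}^nb_jb_{n-j}\equiv2b_n\equiv8\pmod{16}.$$
The coefficient of $t^n$ in $F^2$ then has $2$-adic valuation $3-4n$, a
contradiction.
\end{proof}

\subsection{Proof of Theorems~\ref{thA} and~\ref{thB}}
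By Lemma~\ref{transfer}, the local monodromies are unipotent and have the same
Jordan blocks as the residues.

Let $i\leq6$. Theorem~\ref{main}, applied at each puncture, shows that the cubes
of the three residues vanish. Every irreducible summand of $R^if_*\C$ underlies a
polarizable complex variation of Hodge structure~\cite[Proposition~1.13]{D87}. By
Lemmas~\ref{higgs} and~\ref{two}, every such summand is trivial. So $R^if_*\Q$ is
constant. The assertion about fibres of dimension $\leq6$ follows by hard
Lefschetz.

Let $i\geq7$. If $N^{i-3}\neq0$, then $k\geq i-3>3$, which contradicts the first
assertion of Theorem~\ref{main}. In the same way, the second assertion excludes
$N^{i-5}\neq0$ when $i$ is large. The reduction made in~\S\ref{setup} can only
lower the degree, so it does not affect this argument.\qed

\subsection{Polylogarithms}
The logarithm and the polylogarithms are non-constant periods on the
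thrice-punctured line which belong to mixed objects. In low degree, good reduction
leaves room for no other kind of function.

\begin{coro}
Let $Z\subset X$ be a divisor with simple normal crossings relative to $U$, and
let $i\leq6$. The $i$-th cohomology of the fibres of $X\setminus Z\to U$ is an
iterated extension of constant local systems. Its periods are linear combinations
of iterated integrals of $dt/t$ and $dt/(1-t)$, with coefficients in
$\C[t,1/t,1/(1-t)]$.
\end{coro}

\begin{proof}
The graded pieces of the weight filtration are subquotients of the cohomology, in
degrees $\leq i$, of $X$ and of the intersections of components of
$Z$~\cite{D71}. Theorem~\ref{thA} applies to each of these families. The second
assertion is the usual description of the solutions of a unipotent connection on
$U_\C$.
\end{proof}

\subsection{The theorems of Fontaine and Abrashkin}
Those theorems concern a single variety over $\Z$, and they fail over large number
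fields. Theorem~\ref{thA} is insensitive to the field, but it only concerns
variation: any smooth projective $\OO_K$-scheme gives a constant family over $U$.

No prime can be left out of the hypothesis. The cover $x^p=t$ is finite \'etale
once $p$ is inverted, and the Legendre family is smooth once $2$ is inverted.

\subsection{Holonomy bounds}
For $d=1$, inequality~\eqref{ineq} is a holonomy bound of the kind proved
in~\cite{CDT}, applied to $1$, $\log(1-t)$ and the coordinates of one horizontal
section. The critical case of Theorem~\ref{thA} is $i=6$ and $k=w=3$. There
Proposition~\ref{denom} gives only $\tau=3$ for an individual period, which exceeds
$\log16$. The relation $s_a+s_{d+1-a}=w$, together with Lemma~\ref{zero}, is what
brings this case within reach.

\section{Remarks and perspectives}

The family $X$ has been used only through its polarized variation of Hodge
structure and the properties (C) and (F) of~\S\ref{facts}. Property (F) holds for
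every smooth projective family over $U_K$. Theorems~\ref{thA} and~\ref{thB}
therefore remain true for such a family as soon as its $i$-th Gauss--Manin
connection satisfies (C) at every finite place, whether or not the family has a
smooth model.

We do not decide whether $R^if_*\Q$ must be constant for $i\geq7$, and we do not
claim that $6$ is optimal. The arguments above show that a non-constant example in
degree $7$ would have Jordan blocks of size at most $4$, with at least one block of
size $4$. The method also has a definite limit. By the Schwarz lemma every
admissible map satisfies $|\psi'(0)|<16$, and $\log16<3$. Hence \eqref{ineq} gives
no upper bound for $m$ once $w\geq6$.

\end{document}
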